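\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ba}{\mathbf a}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\Cl}{\mathcal C}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\en}{en}
\DeclareMathOperator{\diag}{diag}

\title[Global density over every irrational rotation]{Global density of reducible cocycles in compact Lie groups over every irrational rotation}
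\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth and analytic one-frequency cocycles in a compact connected Lie group. For every irrational frequency, we prove that coboundaries, and hence reducible cocycles, are dense among the cocycles homotopic to constants. Density of reducible cocycles was known in the smooth category under a recurrent Diophantine condition. We also prove that the invariant curve defining the degree is as regular as the cocycle, and that homotopy class and degree classify the closures of conjugacy classes. An example in $SO(7)$ shows that the density theorem fails with two or more frequencies.

\medskip\noindent\textbf{Keywords.} Quasiperiodic cocycles, compact Lie groups, renormalization, K.A.M. theory, Liouville frequencies.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact connected Lie group with Lie algebra $\fg$, let $\T=\R/\Z$, and let $\alpha$ be irrational. A map $A:\T\to G$ defines the \emph{cocycle}
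\[
(\alpha,A):(x,g)\longmapsto (x+\alpha,A(x)g),
\]
whose iterates are written $(n\alpha,A_n)$. We denote by $SW^\kappa_\alpha(\T,G)$ the space of cocycles of class $C^\kappa$ over $\alpha$, where $\kappa=\infty$ or $\kappa=\omega$. A map $B\in C^\kappa(\T,G)$ \emph{conjugates} $A$ to
\[
A^B=B(\cdot+\alpha)^{-1}A(\cdot)B(\cdot).
\]
All conjugations in our statements have period one. A cocycle is \emph{reducible} if it is conjugate to a constant, and a \emph{coboundary} if it is conjugate to the identity. We write $\Cl(A)$ for the closure of the conjugacy class of $A$. The cocycle is \emph{almost reducible} if $\Cl(A)$ contains a constant, and \emph{almost torus-reducible} if $\Cl(A)$ contains a cocycle with values in a torus.

The first stage of the theory concerns cocycles close to constants over Diophantine rotations. Building on Eliasson's treatment of resonances \cite{El}, Krikorian proved that reducible cocycles are dense there, up to a bounded increase of the period \cite{Kr99}.

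The second stage is global. Krikorian \cite{Kr01} used renormalization to prove density in $SW^\infty_\alpha(\T,SU(2))$ for almost every $\alpha$. Fr\k{a}czek \cite{Fr} obtained it for all \emph{recurrent Diophantine} $\alpha$, those whose orbit under the Gauss map meets a fixed Diophantine class infinitely often. Under the same condition, Karaliolios \cite{Ka16} extended density and almost torus-reducibility to compact semisimple groups, passing to iterates and longer periods when homotopy is an obstruction.

Results for arbitrary frequencies have relied on analyticity, following the work of Avila--Fayad--Krikorian \cite{AFK} and Hou--You \cite{HY} on $SL(2,\R)$. Hou, Pan and Zhou \cite{HPZ} proved that analytic $SO(3)$ cocycles of degree zero are almost reducible for every irrational $\alpha$, on strips that are allowed to shrink. In non-zero degree they keep the recurrent Diophantine condition and raise the question of removing it. The recent note \cite{Ka26} treats the non-trivial homotopy class of $SO(3)$ under a similar condition, and expresses the expectation that the smooth local theory can be freed from arithmetic.

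We remove the arithmetic condition from the global theory. In the next three theorems $\alpha$ is any irrational number, $G$ is any compact connected Lie group, and $\kappa\in\{\infty,\omega\}$.

\begin{theorem}\label{density}
Coboundaries, and therefore reducible cocycles, are dense in the set of cocycles of $SW^\kappa_\alpha(\T,G)$ that are homotopic to a constant.
\end{theorem}

The proof goes through the \emph{invariant curve} of \cite{Fr,Ka16}, the $L^2$ limit
\[
\ba=\lim_{n\to\infty}\tfrac1n A_n^{-1}A_n'.
\]
Almost all its values lie in one adjoint orbit, the \emph{degree} $\deg A$. Their common length is the \emph{energy} $\en A$. The degree is \emph{central} if it consists of a single vector; for semisimple $G$ this means that it is zero. A priori $\ba$ is only measurable.

\begin{theorem}\label{regularity}
The invariant curve of a $C^\kappa$ cocycle is of class $C^\kappa$. For $h\in\deg A$, the cocycle is $C^\kappa$-conjugate to one with values in the centralizer $Z_G(h)$ and with invariant curve identically equal to $h$.
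\end{theorem}

If $h$ is a regular vector, as is every non-zero vector for $SU(2)$ and $SO(3)$, the cocycle is therefore conjugate to one with values in a maximal torus. If moreover $\alpha$ is Diophantine, an abelian cohomological equation brings it to the form $e^{xh}K$ with $K$ constant. For Liouville $\alpha$ that equation has in general no smooth solution. This answers the question of \cite{HPZ}.

\begin{theorem}\label{classification}
In $SW^\kappa_\alpha(\T,G)$ the following hold.
\begin{enumerate}
\item $\Cl(A)=\Cl(\tilde A)$ if and only if $A$ and $\tilde A$ are homotopic and have the same degree.
\item The cocycles of central degree form an open and dense set. The conjugacy class of each of them is dense in its homotopy class.
\item Every $\Cl(A)$ contains a periodic geodesic $x\mapsto e^{x\zeta}$. Thus every cocycle is almost torus-reducible, without passing to an iterate.
\end{enumerate}
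\end{theorem}

In particular, a cocycle is almost reducible if and only if it is homotopic to a constant and has degree zero. The one remaining restriction, to a single frequency, is necessary.

\begin{theorem}\label{several}
Let $d\ge2$ and let $\alpha\in\T^d$ be Diophantine. Then $SW^\infty_\alpha(\T^d,SO(7))$ contains a non-empty open set of cocycles that are homotopic to a constant and not reducible.
\end{theorem}

These cocycles become reducible on a finite cover of $\T^d$. We do not know whether density holds for $d\geq2$ when finite covers are allowed. Nor do we determine, for $d=1$, all the degrees that occur in $\Cl(A)$ when $\deg A$ is not central.

\subsection*{Plan of the proof}
As in \cite{Kr01,Fr,Ka16}, renormalization leads to the study of perturbations of models (Section \ref{sec:ren}), and one lowers the energy by small perturbations until the degree is central. The two local studies have to be made uniform in the frequency.

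Near a non-central model (Section \ref{sec:non}) we keep Krikorian's idea that knowledge of the degree removes the obstructions. We do not try to make the $Z_G(h)$-valued part constant, since that is where small divisors occur. Instead, the measurable invariant curve itself supplies an approximate solution of the linearized equation. A positive commutator estimate in the manner of Mourre \cite{Mo} shows that this solution can be truncated. Commutator methods were applied to the spectral theory of such cocycles in \cite{Ti}.

For central degree (Section \ref{sec:cen}) we use the two operations of Hou and You \cite{HY}: elimination of fast modes, and Floquet reduction of the resonant ones. We perform them on the suspension, with arbitrary holonomy and in norms adapted to the current scale. Since $G$ is compact, the Floquet transformation is bounded at the next scale, however distant that scale is. This is what makes the smooth case accessible.

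\section{Basic definitions and tools}

We fix an embedding $G\subset SO(n_0)$ and the invariant scalar product $\langle X,Y\rangle=\tr X^TY$ on $\fg$. The symbol $\|\cdot\|$ without subscript denotes the $L^2$ norm, or the operator norm on $L^2$. Recall that the centralizer of a torus, or of a vector of $\fg$, is connected, and that the exponential map of a compact connected group is onto.

The space $C^\omega$ carries its usual inductive limit topology. We only use that this topology is finer than the $C^1$ topology, that uniform convergence on a fixed complex strip implies convergence, and that conjugation by a fixed analytic map is continuous. In both categories,
\[
\tilde A\in\Cl(A)\ \Longrightarrow\ \Cl(\tilde A)\subset\Cl(A).
\]
Homotopy classes are open, closed and invariant under conjugation.

We take $\alpha\in(0,1)$, with convergents $p_n/q_n$, and put $\beta_n=(-1)^n(q_n\alpha-p_n)$ and $\alpha_n=\beta_n/\beta_{n-1}$. Then $0<\beta_n<1/q_{n+1}$ and $q_n\beta_{n-1}+q_{n-1}\beta_n=1$.

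\section{The degree and the renormalization scheme}\label{sec:ren}

This section is a variant of the renormalization theory of \cite{Kr01,Fr,Ka16}, with proofs of the statements that we need.

\subsection{The invariant curve}
Put $a_n=A_n^{-1}A_n'$ and $a=a_1$. The operator $\U_AY=\Ad(A^{-1})Y(\cdot+\alpha)$ is an isometry of $L^2(\T,\fg)$, and $a_{n+k}=a_n+\U_A^na_k$ for all $n,k\in\Z$. By von Neumann's theorem, $\ba$ is the orthogonal projection of $a$ on the invariant vectors. Thus
\begin{equation}\label{basic}
\U_A\ba=\ba,\qquad \|a_n-n\ba\|=o(|n|),\qquad \int\langle a_n,Y\rangle=n\int\langle\ba,Y\rangle\quad\text{if }\U_AY=Y.
\end{equation}
By ergodicity $\ba$ takes its values in one adjoint orbit. The invariant curve of $A^B$ is $\Ad(B^{-1})\ba$, and that of the $p$-th iterate is $p\ba$.

\begin{lemma}\label{uniform}
If $\ba$ is continuous, then $a_n/n\to\ba$ uniformly.
\end{lemma}
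\begin{proof}
The continuous functions $r_n=|a_n-n\ba|$ satisfy $r_{n+k}\le r_n+r_k(\cdot+n\alpha)$. Unique ergodicity of the rotation by $k\alpha$ gives $\limsup_n\frac1n\sup r_n\le\frac1k\int r_k$, and the right side tends to $0$.
\end{proof}

\subsection{Convergence of the scheme}
Consider the lattice $\Lambda=\{(k,k\alpha-l):k,l\in\Z\}$. For $\gamma=(t_\gamma,x_\gamma)\in\Lambda$ put $A_\gamma=A_{t_\gamma}$, so that $A_{\gamma+\gamma'}(x)=A_\gamma(x+x_{\gamma'})A_{\gamma'}(x)$. For even $n$ let $\lambda_n=1/\beta_{n-1}$, and parametrize $\Lambda$ by $\nu\in\Z^2$:
\[
\gamma_n(\nu)=\nu_1(-q_{n-1},\beta_{n-1})+\nu_2(q_n,\beta_n)=\Big(\lambda_nt_n(\nu),\frac{\nu_1+\nu_2\alpha_n}{\lambda_n}\Big).
\]
The linear forms $t_n$ satisfy $|t_n(e_i)|\le1$ and $t_n(e_2)-\alpha_nt_n(e_1)=1$. Given $x_0$, set $A^{(n)}_\nu(x)=A_{\gamma_n(\nu)}(x_0+x/\lambda_n)$. By Leibniz's rule,
\begin{equation}\label{growth}
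|\partial^rA^{(n)}_\nu|\le C_r(1+|\nu|)^r\quad\text{on }\R.
\end{equation}
If $A$ is analytic, we also have $|A^{(n)}_\nu(x)|\le Ce^{C|\nu||\Im x|}$ for $|\Im x|\le \lambda_n/C$.

\begin{lemma}\label{limit}
There are $x_0\in\R$, $h\in\deg A$ and a subsequence along which $t_n\to t_\infty$, $\alpha_n\to\alpha_\infty$ and, for every $\nu$,
\[
A^{(n)}_\nu(x)\longrightarrow K_\nu e^{t_\infty(\nu)xh},\qquad K_\nu\in Z_G(h).
\]
The convergence holds in $C^\infty_{\rm loc}(\R)$, and locally uniformly on $\C$ if $A$ is analytic.
\end{lemma}
\begin{proof}
Let $k=\lambda_nt_n(\nu)$. By \eqref{basic} and the continuity of translations in $L^2$, both
\[
\lambda_n^{-1}a_k(x_0+x/\lambda_n)-t_n(\nu)\ba(x_0)\qquad\text{and}\qquad\ba(x_0+x/\lambda_n)-\ba(x_0)
\]
tend to $0$ in $L^2_{\rm loc}$ as functions of $(x_0,x)$. Along a subsequence they tend to $0$ in $L^2_{\rm loc}(dx)$, for all $\nu$ and almost every $x_0$. Fix such an $x_0$ with $h=\ba(x_0)\in\deg A$. The bounds above allow us to extract limits in the stated topologies. The limit of $A_\nu^{(n)}$ has logarithmic derivative $t_\infty(\nu)h$. It fixes $h$, as one sees by passing to the limit in $\Ad(A_k)\ba=\ba(\cdot+k\alpha)$.
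\end{proof}

\begin{proposition}\label{representatives}
Along this subsequence there are smooth maps $B_n:\R\to G$ and smooth cocycles $(\alpha_n,\tilde A^{(n)})$ whose invariant curves are $\Ad(B_n^{-1})\ba(x_0+\cdot/\lambda_n)$ on $[0,1]$, such that $\tilde A^{(n)}$ converges in $C^\infty$ to a loop
\begin{equation}\label{limitloop}
M(x)=e^{xh}e^{-(x+\alpha_\infty)Z}Ke^{xZ},\qquad K\in Z_G(h),\quad [Z,h]=0.
\end{equation}
\end{proposition}
\begin{proof}
Write $K_{e_1}=e^Z$ with $[Z,h]=0$, and let $B_\infty(x)=e^{xZ}e^{t_\infty(e_1)x(x-1)h/2}$. Then
\[
E_n(x)=B_\infty(x+1)^{-1}A^{(n)}_{e_1}(x)B_\infty(x)\longrightarrow I .
\]
Take a smooth $\psi$ equal to $0$ near $0$ and to $1$ near $1$. Put $B_n(x)=B_\infty(x)\exp(\psi(x)\log E_n(x-1))$ on $[0,1]$, and extend $B_n$ by $B_n(x+1)=A^{(n)}_{e_1}(x)B_n(x)$. These maps are smooth and converge to $B_\infty$. The map
\[
\tilde A^{(n)}=B_n(\cdot+\alpha_n)^{-1}A^{(n)}_{e_2}B_n
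\]
is periodic. Its limit has the form \eqref{limitloop} because $t_\infty(e_2)-\alpha_\infty t_\infty(e_1)=1$.

With $l=\lfloor j\alpha_n\rfloor$, its $j$-th iterate is $B_n(\cdot+j\alpha_n-l)^{-1}A^{(n)}_{(-l,j)}B_n$. Since $t_n(-l,j)=j+O(1)$, dividing the logarithmic derivative by $j$ and letting $j\to\infty$ gives the invariant curve.
\end{proof}

\begin{corollary}\label{discrete}
Only finitely many degrees have energy below a given bound. Every $\tilde A$ sufficiently $C^1$-close to $A$ satisfies either $\en\tilde A<\en A$ or $\deg\tilde A=\deg A$.
\end{corollary}
\begin{proof}
Let $i\tau$ be an eigenvalue of $h$ on $\C^{n_0}$, of multiplicity $k$. The loop \eqref{limitloop} preserves the eigenspace, and its determinant there is a constant times $e^{ik\tau x}$. Hence $k\tau\in2\pi\Z$ and $\exp(n_0!\,h)=I$. In a Cartan subalgebra such vectors form a lattice, which proves the first claim.

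Suppose that $\tilde A\to A$ in $C^1$ along a sequence with $\en\tilde A\ge\en A$. By \eqref{basic}, $\|\tilde\ba\|^2=\int\langle\tilde\ba,\tilde a_n/n\rangle$ for every $n$. Fixing $n$ large and then letting $\tilde A\to A$, we get $\|\tilde\ba\|^2-\int\langle\tilde\ba,\ba\rangle\to0$. Therefore
\[
\|\tilde\ba-\ba\|^2=\|\ba\|^2-\|\tilde\ba\|^2+o(1)\le o(1).
\]
By the first claim the degrees eventually coincide.
\end{proof}

\begin{remark}
One cannot in general assert $e^h=I$, as is done in \cite[Theorem 6.1]{Ka16}. The $SU(3)$ cocycle
$\left(\begin{smallmatrix}0&e^{2\pi ix}\\1&0\end{smallmatrix}\right)\oplus(-e^{-2\pi ix})$
has a diagonal second iterate, and its degree is $\pi i\diag(1,1,-2)$. Corollary \ref{discrete} is the only quantization we use.
\end{remark}

\section{Perturbations of non-central models}\label{sec:non}

We prove Theorem \ref{regularity}, and then show that a cocycle of non-central degree is accumulated by cocycles of smaller energy. The constants in \S\S\ref{ss:not}--\ref{ss:it} do not depend on the frequency.

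\subsection{Notation}\label{ss:not}
Fix a non-central $h$. Let $L=Z_G(h)$, with Lie algebra $\fl$, and let $\fm=\fl^\perp$. The polar decomposition of $\ad h$ defines a complex structure on $\fm$ for which $L$ acts unitarily and $-i\ad h$ is positive definite.

There is $\delta>0$, depending only on the ray of $h$, such that every $\mu\in\fl$ with $|\mu-h|<\delta|h|$ satisfies
\begin{equation}\label{cone}
-i\ad\mu\ge-\tfrac i2\ad h>0\ \text{ on }\fm,\qquad \langle h-u,\mu\rangle\ge\tfrac14|h-u|^2\ \text{ for all }u\in\Ad(G)h.
\end{equation}
For the second inequality, note that $\langle h-u,h\rangle=\frac12|h-u|^2$. Moreover the $\fl$-component of $h-u$ is $O(|h-u|^2/|h|)$, because the orbit is compact and tangent to $\fm$ at $h$.

We call a smooth loop $M:\T\to L$ \emph{$h$-adapted} if $\mu=M^{-1}M'$ satisfies
\[
\sup|\mu-h|<\delta|h|,\qquad\int\langle\mu,h\rangle=|h|^2 .
\]
Since $h\perp[\fl,\fl]$, the form $\langle g^{-1}dg,h\rangle$ is closed on $L$. The integral is thus a homotopy invariant, and being adapted is $C^1$-open among loops in $L$.

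Every element of $G$ near $L$ is uniquely $Me^F$ with $M\in L$ and $F\in\fm$ small, and $M,F$ depend smoothly on it. We write $\U$ for the unitary operator induced by $\U_M$ on $L^2(\T,\fm)$.

\subsection{A priori estimates}

\begin{lemma}\label{apriori}
Let $M$ be $h$-adapted, and let $F:\T\to\fm$ satisfy $\e=\|F\|_{C^1}\le1$. If $h$ belongs to the degree of $A=Me^F$, then $\|\ba-h\|\le C\e$. Moreover, there is $v\in L^2(\T,\fm)$ with
\begin{equation}\label{approx}
(\U-1)v=F+R,\qquad\|v\|\le C\e,\qquad\|R\|\le C\e^2 .
\end{equation}
\end{lemma}
\begin{proof}
We have $a-\mu=[\mu,F]+F'+O(\e^2)$, and $[\mu,F]+F'$ is orthogonal to $h$. Also $\int\langle\ba,a\rangle=|h|^2=\int\langle h,\mu\rangle$. By \eqref{cone},
\[
\tfrac14\|h-\ba\|^2\le\int\langle h-\ba,\mu\rangle=\int\langle\ba,a-\mu\rangle\le C\e\|\ba-h\|+C\e^2 .
\]
This is the first claim. The invariance of $\ba$ reads
\[
\U_M\ba=e^{\ad F}\ba=\ba+[F,h]+O(\e|\ba-h|+\e^2).
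\]
Define $v$ by requiring that $[v,h]$ be the $\fm$-component of $\ba$. Since $\U_M$ commutes with $\ad h$ and with the projection on $\fm$, \eqref{approx} follows.
\end{proof}

\subsection{The local conjugation lemma}
The function $v$ is only measurable, so we must truncate it. The operator $\U$ moves Fourier mass in one direction at a definite speed. Hence an almost invariant vector carries little mass near the cut.

\begin{lemma}\label{truncation}
In Lemma \ref{apriori}, suppose that $\|M\|_{C^{r+3}}+\|F\|_{C^{r+3}}\le\Gamma_rN^r$ for all $r\ge0$. Let $S$ be the Fourier truncation to $|\xi|\le N'=N^{9/8}$. For every integer $k\ge1$ there is $C_k$, depending only on $k$, $h$ and the $\Gamma_r$, such that for $N\ge C_k$
\[
\|(\U-1)Sv-F\|\le C_k\big(N^{1/2}\e^{3/2}+N^{1-k/8}\big).
\]
\end{lemma}
\begin{proof}
Let $\M=\Ad(M^{-1})|_\fm$. The Fourier matrix of $\U$ is $\hat\M(j-l)e^{2\pi il\alpha}$, and the hypothesis gives
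\begin{equation}\label{kernel}
\sum_u|\hat\M(u)|(1+u^2)(1+|u|/N)^{2k}\le C_k .
\end{equation}
We identify functions of the frequency with Fourier multipliers, and let $X$ be the multiplier $\xi$. Since $\M'=-(\ad\mu)\M$, we have $[X,\U]=-\frac1{2\pi}(-i\ad\mu)\U$. Thus $\U^*[X,\U]\le-2c$ for some $c=c(h)>0$, by \eqref{cone}. Set
\[
w(\xi)=(1+|\xi-N'|/N)^{-k},\qquad W(\xi)=\int_{-\infty}^\xi w^2 .
\]
For $u=j-l\neq0$, the two quotients
\[
\frac{w(j)}{w(l)}\qquad\text{and}\qquad\frac{W(j)-W(l)}{u\,w(j)w(l)}
\]
lie between $(1+|u|/N)^{-2k}$ and $(1+|u|/N)^{2k}$. They therefore differ from $1$ by at most $2k\frac{|u|}N(1+|u|/N)^{2k}$. By \eqref{kernel} and Young's inequality,
\[
\U^*w=w(\U^*+E_1),\qquad[W,\U]=w([X,\U]+E_2)w,\qquad\|E_i\|\le C_k/N .
\]
For $N$ large it follows that $W-\U^*W\U=-\U^*[W,\U]\ge cw^2$. Applying this to $v$,
\[
c\|wv\|^2\le\langle Wv,v\rangle-\langle W\U v,\U v\rangle\le2\|v\|\,\|W(F+R)\| .
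\]
Now $0\le W\le2N$ everywhere, and $W\le C_kN(N/N')^{2k-1}$ on $\xi\le N'/2$. The part of $F$ with frequencies above $N'/2$ has norm at most $C_k(N/N')^{2k-1}$. Hence $\|W(F+R)\|\le C_kN(\e^2+N^{-(2k-1)/8})$, and
\[
\|wv\|\le C_k\big(N^{1/2}\e^{3/2}+N^{1-k/8}\big).
\]
The same bound holds for $w_-(\xi)=w(-\xi)$, using $-W(-\xi)$ in place of $W$.

The $(j,l)$ entry of $[\U,S]$ vanishes unless $N'$ or $-N'$ lies between $j$ and $l$. In that case $1\le(w(l)+w_-(l))(1+|j-l|/N)^k$. So \eqref{kernel} gives $\|[\U,S]v\|\le C_k(\|wv\|+\|w_-v\|)$. We conclude from
\[
(\U-1)Sv-F=[\U,S]v+SR-(1-S)F,\qquad\|(1-S)F\|\le C_kN^{-k/8}.\qedhere
\]
\end{proof}

\subsection{Iteration}\label{ss:it}

\begin{proposition}\label{smoothcurve}
Consider a sequence of smooth cocycles, over arbitrary irrational frequencies, whose degree is the orbit of $h$. If they converge in $C^\infty$ to an $h$-adapted loop $M$, then all but finitely many have a smooth invariant curve.
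\end{proposition}
\begin{proof}
Let $N_{j+1}=N_j^{9/8}$, with $N_0$ large in terms of $M$ and the $C^r$ bounds of the sequence. Take a term $(\alpha,A)$ with $\|A-M\|_{C^1}\le N_0^{-1}$ whose component $F_0$ satisfies $\|F_0\|_{C^1}\le N_0^{-20}$. We construct conjugates
\[
A^{(j)}=A^{B_j}=M^{(j)}e^{F_j},\qquad B_j=e^{Y_0}\cdots e^{Y_{j-1}},\qquad \e_j:=\|F_j\|_{C^1}\le N_j^{-20}.
\]
Here $Y_j$ is the function $Sv$ of Lemma \ref{truncation} for $A^{(j)}$ and $N=N_j$. It is a trigonometric polynomial of degree at most $N_{j+1}$, and $\|Y_j\|\le C\e_j$.

We first check the hypotheses of the lemmas at step $j$. In the submultiplicative norm
\[
\sum_u|\hat f(u)|(1+|u|)^3(1+|u|/N_j)^r,
\]
each $Y_i$ with $i<j$ has size at most $C2^rN_{i+1}^{7/2}N_i^{-20}\le C2^rN_i^{-16}$. Hence $\|A^{(j)}\|_{C^{r+3}}\le C_rN_j^r$, with $C_r$ independent of $j$ and $N_0$. The standard estimate for composition with a smooth map gives the same bounds for $M^{(j)}$ and $F_j$. Taking $r=0$ we also get $\|A^{(j)}-M\|_{C^1}\le C/N_0$, so $M^{(j)}$ is adapted.

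With $\U=\U_{M^{(j)}}$ we have $A^{(j+1)}=M^{(j)}e^{-\U Y_j}e^{F_j}e^{Y_j}$. Since $|F_{j+1}|$ is comparable to the distance from $A^{(j+1)}$ to $L$,
\[
|F_{j+1}|\le C\big(|F_j+Y_j-\U Y_j|+|F_j|^2+|Y_j|^2+|\U Y_j|^2\big).
\]
The quadratic terms have $L^2$ norm at most $CN_{j+1}^{1/2}\e_j^2$. Suppose that $\e_j\le N_j^{-\sigma}$ with $\sigma\ge20$, and take $k\ge12\sigma+4$ in Lemma \ref{truncation}. For $N_j$ large in terms of $\sigma$ we obtain $\|F_{j+1}\|\le C_\sigma N_j^{(1-3\sigma)/2}$. Interpolating $H^2$ between $L^2$ and $H^{40}$,
\[
\e_{j+1}\le C\|F_{j+1}\|^{19/20}N_{j+1}^2\le C_\sigma N_j^{2.725-1.425\sigma}\le N_j^{-5\sigma/4}=N_{j+1}^{-10\sigma/9}.
\]
The case $\sigma=20$ closes the induction. Applying the same estimate repeatedly shows that, for each $i$, eventually $\e_j\le N_j^{-20(10/9)^i}$. So $\sum\|Y_j\|_{C^r}<\infty$ for all $r$, and $B_j$ converges in $C^\infty$ to some $B$. By Lemma \ref{apriori}, $\|\Ad(B_j^{-1})\ba-h\|\to0$. Thus $\ba=\Ad(B)h$.
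\end{proof}

\subsection{Proof of Theorem \ref{regularity}}
There is nothing to prove if the degree is central. Otherwise, take $h$ and the cocycles of Proposition \ref{representatives}. Their $p$-th iterates converge to a loop of the form $e^{pxh}e^{-(x+p\alpha_\infty)Z}K'e^{xZ}$ with $K'\in L$. Its logarithmic derivative is $ph+Z-\Ad(g)Z$ with $g=g(x)\in L$, so the loop is $ph$-adapted for $p$ large. Proposition \ref{smoothcurve}, applied with $ph$, shows that $\ba$ coincides with a smooth function on some interval. By invariance and minimality it is smooth on $\T$.

As $L$ is connected, the loop $\ba$ in $G/L$ lifts to a smooth loop $B$ with $\ba=\Ad(B)h$. Then $M=A^B$ takes values in $L$ and has invariant curve $h$. This settles the case $\kappa=\infty$.

Now let $A$ be analytic. We use a cone field in the complexified phase, as in \cite{AK,AJS}. Split $\C^{n_0}=V_1\oplus V_2$ into the spectral subspaces of the Hermitian matrix $ih$ above and below one of its gaps. By Lemma \ref{uniform}, after replacing $A$ by an iterate, there is $c>0$ such that the eigenvalues of $i\mu=iM^{-1}M'$ on $V_1$ exceed those on $V_2$ by $2c$. For $z=x+iy$ put $\tilde B(z)=B(x)+iyB'(x)$. Then
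\[
\tilde B(z+\alpha)^{-1}A(z)\tilde B(z)=M(x)\big(I+y\,i\mu(x)\big)+O(y^2).
\]
For small $y>0$, this cocycle acts on the graphs of continuous families of linear maps $V_1\to V_2$ of norm at most $1$. The action contracts by $1-cy$ and moves the zero family by $O(y^2)$. Its fixed point is therefore $O(y)$.

We obtain an $A$-invariant field of subspaces $E(z)$ that tends uniformly to $B(x)V_1$ as $y\to0^+$. It is holomorphic, since near any $z_0$ it is the uniform limit of the holomorphic maps
\[
z\longmapsto A_n(z-n\alpha)\tilde B(z_0-n\alpha)V_1 .
\]
For $y<0$ the same argument applies to the inverse cocycle. By Morera's theorem $B(x)V_1$ is analytic. This holds for every gap, so the spectral projections of $\ba$ are analytic, and so is $\ba$.

Finally, approximate $B$ by an analytic loop $B_1$. Then $\Ad(B_1^{-1})\ba=\Ad(e^Y)h$ for a small analytic $Y:\T\to\fm$, and $B_1e^Y$ is the required conjugation.\qed

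\subsection{Accumulation by cocycles of smaller energy}

\begin{proposition}\label{lower}
A $C^\kappa$ cocycle of non-central degree is a $C^\kappa$ limit of cocycles of smaller energy.
\end{proposition}
\begin{proof}
By Theorem \ref{regularity} we may assume that the cocycle is an $L$-valued loop $M$ with invariant curve $h$. Put $\Sigma_n=\sum_{j<n}\U^j$. We claim that some $F\in C^\kappa(\T,\fm)$ satisfies $\sup_n\|\Sigma_nF\|=\infty$.

Let $\Pi$ be the projection on the frequencies $\ge0$, and let $T=\U^*[\Pi,\U]=\U^*\Pi\U-\Pi$. The $(j,l)$ entry of $[\Pi,\U]$ vanishes unless $|j-l|=|j|+|l|$. So the entries of $[\Pi,\U]$ and of $T$ decay rapidly in $|j|+|l|$, and exponentially if $\kappa=\omega$. In particular both operators are of trace class. With $\M$ as above,
\[
\tr T=\sum_uu\,|\hat\M(u)|_{HS}^2=-\frac1{2\pi}\int\tr_\fm(-i\ad\mu)=-\frac1{2\pi}\tr_\fm(-i\ad h)\ne0 .
\]
The last equality follows from \eqref{basic}, since $\mu\mapsto\tr_\fm(-i\ad\mu)$ is an $L$-invariant linear form. For $j\ge1$, cyclicity of the trace gives
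\[
j\tr(\U^jT)=j\tr(\U^{j-1}[\Pi,\U])=\tr[\Pi,\U^j]=0,
\]
because $[\Pi,\U^j]$ has zero diagonal. Taking adjoints, $\tr(\U^jT)=0$ also for $j\le-1$. Therefore
\[
\tr(\Sigma_nT\Sigma_n^*)=n\tr T .
\]
Suppose that the claim fails. Apply the Banach--Steinhaus theorem on $C^\infty$, or on the space of $F$ with $\sum|\hat F(u)|e^{\eta|u|}<\infty$ for a small $\eta>0$. It bounds $\|\Sigma_ne_j\|$ on the Fourier basis, uniformly in $n$, by a polynomial in $|j|$, respectively by $Ce^{\eta|j|}$. Then
\[
|\tr(\Sigma_nT\Sigma_n^*)|\le\sum_{j,l}|T_{jl}|\,\|\Sigma_ne_j\|\,\|\Sigma_ne_l\|
\]
is bounded. This contradiction proves the claim.

Take such an $F$, and suppose that $\en(Me^{\e F})\ge\en M$ along a sequence $\e\to0^+$. By Corollary \ref{discrete} these cocycles eventually have the same degree as $M$. By Lemma \ref{uniform} and \eqref{basic}, some iterate $M_p$ is $ph$-adapted. The $p$-th iterate of $Me^{\e F}$ is $O(\e)$-close to $M_p$ in $C^1$, so Lemma \ref{apriori} shows that its invariant curve satisfies $\|p\ba_\e-ph\|\le C\e$.

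The second half of the proof of that lemma, applied to $Me^{\e F}$ itself, now gives $v_\e$ with $\|v_\e\|\le C\e$ and $\|(\U-1)v_\e-\e F\|\le C\e^2$. Hence $\|\Sigma_nF\|\le2C+Cn\e$. Letting $\e\to0$ contradicts the choice of $F$. So $\en(Me^{\e F})<\en M$ for all small $\e>0$.
\end{proof}

\section{The local theory for central degree}\label{sec:cen}

In this section $\ba\equiv h$ is central. A \emph{model} is a loop
\[
M_{Z,K}(x)=e^{xh}e^{-(x+\alpha)Z}Ke^{xZ},\qquad Z\in\fg,\quad K\in G,\quad e^ZK=e^hKe^Z .
\]
The last relation expresses periodicity. Our goal is the following statement.

\begin{proposition}\label{central}
Let $A\in SW_\alpha^\kappa(\T,G)$ have central degree $h$, and let $s\ge4$. There are $c_j\in C^\kappa(\T,G)$ and models $M^{(j)}=M_{Z_j,K_j}$, with $Z_j$ bounded, such that
\[
A^{c_j}-M^{(j)}\to0\qquad\text{and}\qquad A-c_j(\cdot+\alpha)M^{(j)}c_j^{-1}\to0 .
\]
The convergence is in $C^{s-3}$ if $\kappa=\infty$, and uniform on a fixed complex strip if $\kappa=\omega$.
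\end{proposition}

\subsection{Notation}
Put $\hat A_\gamma(x)=e^{-t_\gamma(x+x_\gamma/2)h}A_\gamma(x)$. Then
\[
\hat A_{\gamma+\gamma'}(x)=\sigma(\gamma,\gamma')\hat A_\gamma(x+x_{\gamma'})\hat A_{\gamma'}(x),\qquad\sigma(\gamma,\gamma')=e^{(t_\gamma x_{\gamma'}-t_{\gamma'}x_\gamma)h/2}.
\]
A \emph{frame} is a smooth map $B:\R^2\to G$ such that, for some $\rho:\Lambda\to G$ and all $z=(t,x)$,
\begin{equation}\label{frame}
B(z+\gamma)=\hat A_\gamma(x)B(z)\rho(\gamma)^{-1}.
\end{equation}
Necessarily
\begin{equation}\label{twisted}
\rho(\gamma+\gamma')=\sigma(\gamma,\gamma')\rho(\gamma)\rho(\gamma'),
\end{equation}
so $\Ad\rho$ is a homomorphism. The \emph{trace} of the frame is $b=B(0,\cdot)$, and its \emph{defect} is $F=B^{-1}\partial_tB$. The defect is \emph{equivariant}, meaning that $F(z+\gamma)=\Ad\rho(\gamma)F(z)$.

Measuring matrices in operator norm, we use
\[
\|f\|_{s,\lambda}=\sum_{r\le s}\frac{\sup|\partial_x^rf|}{r!\,\lambda^r}\quad\text{if }\kappa=\infty,\qquad\|f\|_{\omega,\delta}=\sup_{t\in\R,\,|\Im x|<\delta}|f|\quad\text{if }\kappa=\omega .
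\]
In the second case $f$ is continuous, and holomorphic in $x$. We write $\|\cdot\|_*$ for either norm. Both are submultiplicative and invariant under real translations, and $\|b^{-1}\|_*=\|b^T\|_*=\|b\|_*$.

\subsection{The initial frame}

\begin{lemma}\label{initial}
Along a subsequence there are frames with $\|b\|_*<\infty$ and $\lambda_n\|F\|_*\to0$, where the norm is $\|\cdot\|_{s,\lambda_n}$, respectively $\|\cdot\|_{\omega,1/\lambda_n}$.
\end{lemma}
\begin{proof}
We use Lemma \ref{limit} and the coordinates $(t/\lambda_n,\lambda_n(x-x_0))$, in which $\Lambda$ is a unimodular lattice with a convergent basis. After a further extraction, $\hat A_{\gamma_n(\nu)}$ converges to a constant $\rho_\infty(\nu)$. The factor $\sigma(\gamma_n(\nu),\gamma_n(\nu'))$ does not depend on $n$. Hence $\rho(\gamma_n(\nu)):=\rho_\infty(\nu)$ satisfies \eqref{twisted}.

Let $\psi$ be the convolution of $e^{-\pi|z|^2}$ with the indicator of the fundamental parallelogram. It is entire, and $\sum_\gamma\psi(z+\gamma)=1$. The matrix-valued function
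\[
\tilde B(z)=\sum_{\gamma\in\Lambda}\psi(z+\gamma)\hat A_\gamma(x)^{-1}\rho(\gamma)
\]
satisfies \eqref{frame}. The Gaussian decay dominates the growth in \eqref{growth} and in its analytic analogue. So $\tilde B\to I$ with all derivatives on compact subsets of $\R^2$, respectively of $\R\times\C$.

Compose $\tilde B$ with the nearest-point projection onto $G$, which is real analytic near $G$ and commutes with left and right multiplication by $G$. This gives a frame whose rescaled defect tends to $0$ near a fundamental domain, hence everywhere by equivariance. In the original coordinates this is the claim.
\end{proof}

\subsection{The local conjugation lemma}

\begin{lemma}\label{step}
There are $\theta_0,D>0$, depending only on $G$, with the following property. Let $0<\theta\le\theta_0$, $q=q_n$ and $Q=1/\beta_n$, and let a frame satisfy $q\|F\|_*\le\theta^{D+2}$. Then there are an integer $1\le m\le\theta^{-D}$ and a new frame, with trace $b^+$ and defect $F^+$, satisfying these estimates.
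\begin{enumerate}
\item If $\|\cdot\|_*=\|\cdot\|_{s,\lambda}$ and $Q\ge\lambda$, then
\[
\|F^+\|_{s,Q}\le C_s(m\lambda/Q)^s\|F\|_*,\qquad\|b^+\|_{s,Q}\le C_s\|b\|_* .
\]
\item If $\|\cdot\|_*=\|\cdot\|_{\omega,\delta}$ and $u:=\theta\delta Q/m\ge1$, then, with $\delta^+=(1-4\theta)\delta$,
\[
\|F^+\|_{\omega,\delta^+}\le Ce^{-8u}\|F\|_*,\qquad\|b^+\|_{\omega,\delta^+}\le Ce^{2u}\|b\|_* .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta=q_n\alpha-p_n$ and $\gamma_*=(q,\beta)\in\Lambda$. The pigeonhole principle in $\Ad(G)$ gives $m\le\theta^{-D}$, with $D=\dim G+1$, such that
\[
\Ad\rho(\gamma_*)^m=e^{\ad H},\qquad H\in[\fg,\fg],\quad|H|\le\theta .
\]
Since $\Ad\rho(\Lambda)$ is abelian and the logarithm is locally unique, every $\rho(\gamma)$ commutes with $H$. Put $T=mq$ and $\Xi=Q/m$, so that $T\|F\|_*\le\theta^2$. We write $(\tau,\xi)$ for the frequency of $e^{2\pi i(\tau t+\xi x)}$.

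\smallskip\noindent\emph{Step 1: elimination of the fast modes.}
Fix an even real $\chi\in C_c^\infty(-\frac18,\frac18)$ equal to $1$ near $0$. Let $P$ and $J$ be the multipliers $\chi(T\tau)$ and $(1-\chi(T\tau))/(2\pi i\tau)$. They are convolutions in $t$ with real kernels of $L^1$ norms at most $C$ and $CT$, and $\partial_tJ=1-P$. For equivariant $Y$, the frame $Be^Y$ has defect $F+\partial_tY+\mathcal N$, where
\[
\mathcal N=(e^{-\ad Y}-1)F+\sum_{k\ge1}\frac{(-\ad Y)^k}{(k+1)!}\,\partial_tY .
\]
Substitute $Y=-JV$ and $\partial_tY=(P-1)V$. On the ball $\|V\|_*\le2\|F\|_*$ of equivariant functions, the map $V\mapsto F+\mathcal N$ is a contraction, with constant $C\theta^2$. Its fixed point gives a frame $Be^Y$ with defect $F_1=PV$, and
\[
\|Y\|_*\le C\theta^2,\qquad\|F_1\|_*\le C\|F\|_* .
\]
The function $V$ is smooth. Indeed, the same fixed point problem in the supremum norm on $\R^2$ has a solution that depends smoothly on $F$ and commutes with translations, and $z\mapsto F(\cdot+z)$ is smooth in that norm.

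\smallskip\noindent\emph{Step 2: reduction of the resonances.}
The map $B_2=Be^Ye^{tH/T}$ is a frame for $\rho_2(\gamma)=\rho(\gamma)e^{-t_\gamma H/T}$. Its defect is
\[
F_2=H/T+\Ad(e^{-tH/T})F_1 .
\]
On each joint eigenspace of $\Ad\rho_2$, the function $F_2$ is a character times a $\Lambda$-periodic function, so it has a Fourier series. Its frequencies satisfy $|T\tau|\le\frac14$ if $\theta_0$ is small.

As $\Ad\rho_2(m\gamma_*)=1$, the function $F_2$ has the period $m\gamma_*=(T,\pm1/\Xi)$. Thus its frequencies also satisfy $T\tau\pm\xi/\Xi\in\Z$. Let $\bar F$ be its average along this period, and let $F_3=F_2-\bar F$. For the frequencies of $F_3$ the integer is non-zero, so
\begin{equation}\label{gap}
|\xi|\ge\tfrac34\Xi\ \text{ on the spectrum of }F_3,\qquad\|F_3\|_*\le C\|F\|_* .
\end{equation}
Moreover $\bar F(t,x)=f(x-\beta t/q)$ with $\|f\|_*\le2\theta/T$.

\smallskip\noindent\emph{Step 3: Floquet reduction.}
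Solve $\phi'=(q/\beta)f\phi$ with $\phi(0)=I$, and put $\Phi(t,x)=\phi(x-\beta t/q)$. Then $\partial_t\Phi=-\bar F\Phi$. Since $\bar F$ is equivariant, uniqueness for this differential equation gives
\[
\Phi(z+\gamma)=\rho_2(\gamma)\Phi(z)\rho^+(\gamma)^{-1}
\]
for constants $\rho^+(\gamma)\in G$. Hence $B_2\Phi$ is a frame, with
\[
F^+=\Phi^{-1}F_3\Phi,\qquad b^+=b\,e^{Y(0,\cdot)}\phi .
\]
The coefficient of the differential equation satisfies $\|(q/\beta)f\|_*\le2\theta\Xi$, and $|\phi|=1$ on $\R$.

In case (1), differentiating the equation gives $\|\Phi^{\pm1}\|_{s,Q}\le C_s$, because $\lambda,\Xi\le Q$. By \eqref{gap} and Bernstein's inequality, $\sup|\partial_x^rF_3|\le C_s\Xi^{r-s}\lambda^s\|F\|_*$ for $r\le s$. The estimates follow.

In case (2), Gronwall's lemma gives $\|\Phi^{\pm1}\|_{\omega,\delta}\le e^{2u}$. Put $\eta=\delta-\delta^+$, so that $\eta\Xi=4u$. Choose a smooth $\chi_+$ equal to $0$ below $\frac12$ and to $1$ above $\frac34$. The part of $F_3(t,\cdot+iy)$ with positive frequencies is obtained from $F_3(t,\cdot+iy-i\eta)$ by the multiplier $\chi_+(\xi/\Xi)e^{-2\pi\eta\xi}$. The kernel of this multiplier has $L^1$ norm at most $C(1+\eta\Xi)e^{-\pi\eta\Xi}\le Ce^{-12u}$. The negative frequencies are symmetric. So $\|F_3\|_{\omega,\delta^+}\le Ce^{-12u}\|F\|_*$, and the estimates follow.
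\end{proof}

\subsection{Iteration and conclusion}
We prove Proposition \ref{central}. Start from a frame given by Lemma \ref{initial}, and relabel its scale $\lambda_0$. At stage $j$ we use parameters $\theta_j$ and $R_j$ specified below. We choose $n$ with $q_n\le R_j\lambda_j<q_{n+1}$, apply Lemma \ref{step}, and set $\lambda_{j+1}=1/\beta_n$. Then $r_j:=\lambda_{j+1}/\lambda_j>R_j$. With $\e_j=\lambda_j\|F_j\|_*$, the smallness hypothesis of the lemma holds if $R_j\e_j\le\theta_j^{D+2}$. We may take $\e_0$ as small as we please.

\smallskip\noindent\emph{The smooth case.}
At stage $j$ we use the norm $\|\cdot\|_{s,\lambda_j}$. Take $\theta_j=\theta_0$, and $R_j$ equal to a constant $R\ge\max(2,C_s\theta_0^{-Ds},C_s^2)$. Then
\[
\e_{j+1}\le C_s\theta_0^{-Ds}r_j^{1-s}\e_j\le r_j^{2-s}\e_j ,
\]
so the induction continues. We obtain $\|F_j\|_*=O(\lambda_j^{1-s})$ and $\|b_j\|_*^2=O(C_s^{2j})=O(\lambda_j)$. Therefore
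\begin{equation}\label{smoothrate}
\lambda_j^{s-3}\|b_j\|_*^2\|F_j\|_*\to0 .
\end{equation}

\smallskip\noindent\emph{The analytic case.}
Take $\theta_j=2^{-j}\theta_*$ with $\theta_*$ small, and $R_j=\theta_j^{-2D-2}$. At stage $j$ we use the strip $\delta_j$, where $\delta_0=1/\lambda_0$ and $\delta_{j+1}=(1-4\theta_j)\delta_j\ge\delta_0/2$. The parameter $u$ of the lemma satisfies
\[
u\ge\tfrac12\theta_j^{D+1}r_j\ge\tfrac12\sqrt{r_j}\ge1 .
\]
If $\e_j\le\theta_j^{3D+4}$, the lemma applies and gives
\[
\e_{j+1}\le Cr_je^{-4\sqrt{r_j}}\e_j\le2^{-3D-4}\e_j ,
\]
so the induction continues. At each stage $\|b_j\|_*^2\|F_j\|_*$ is multiplied by at most $Ce^{-4u}\le\frac12$. Therefore
\begin{equation}\label{analyticrate}
\|b_j\|_{\omega,\delta_0/2}^2\,\|F_j\|_{\omega,\delta_0/2}\to0 .
\end{equation}

\smallskip\noindent\emph{Return to cocycles.}
Given a frame, write $\rho(0,1)=e^Z$ with $Z$ bounded in terms of $G$, and put $K=e^{\alpha h/2}\rho(1,\alpha)$. By \eqref{twisted}, $M_{Z,K}$ is a model. By \eqref{frame}, $c(x)=b(x)e^{xZ}$ is $1$-periodic.

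Let $\Psi(x)=b(x)^{-1}B(1,x)$. Integrating $\partial_tB=BF$ gives $\|\Psi-I\|_*\le e^{\|F\|_*}-1$. Relation \eqref{frame} for $\gamma=(1,\alpha)$ reads $A(x)=e^{xh}b(x+\alpha)\Psi(x+\alpha)Kb(x)^{-1}$. Thus
\begin{align*}
A^c-M_{Z,K}&=e^{xh}e^{-(x+\alpha)Z}\big(\Psi(x+\alpha)-I\big)Ke^{xZ},\\
A-c(\cdot+\alpha)M_{Z,K}c^{-1}&=e^{xh}b(x+\alpha)\big(\Psi(x+\alpha)-I\big)Kb(x)^{-1}.
\end{align*}
By \eqref{smoothrate} or \eqref{analyticrate}, both differences tend to $0$ as required.\qed

\subsection{Conjugation between models}
We use the following theorem of Borel, Friedman and Morgan \cite[Theorem 1.3.1 and its proof]{BFM}, applied to each simple factor.

\begin{quote}
Let $G'$ be a compact simply connected Lie group, and let $z$ be central in $G'$. There are a pair $(u_0,v_0)$ with commutator $z$, and a torus $S'$ commuting with $u_0$ and $v_0$, such that every pair with commutator $z$ is simultaneously conjugate to $(u_0s,v_0s')$ for some $s,s'\in S'$.
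\end{quote}

For $z=1$ this is Borel's theorem that two commuting elements of $G'$ lie in a common torus.

\begin{corollary}\label{sameclosure}
Two homotopic cocycles of central degree have the same $\Cl$.
\end{corollary}
\begin{proof}
The universal cover of $G$ is $\mathfrak z\times G'$, where $\mathfrak z$ is the center of $\fg$. Lifting a model to it shows that the homotopy class of $M_{Z,K}$ determines both $h$ and the commutator $z\in G'$ of lifts of $e^Z$ and $K$. Fix a homotopy class. Let $S\subset G$ be the torus generated by $\exp\mathfrak z$ and the image of $S'$, and keep the names $u_0,v_0$ for their images in $G$. Write $u_0=e^{Z_0}$ with $Z_0$ commuting with $S$.

If $e^Z=e^{Z'}$, the periodic map $e^{-xZ}e^{xZ'}$ conjugates $M_{Z,K}$ to $M_{Z',K}$. Every model in the class is therefore conjugate to
\[
M_{Z_0+\zeta,\,v_0s'}=M_{Z_0,v_0}\,s'e^{-\alpha\zeta},\qquad\zeta\in\operatorname{Lie}S,\quad s'\in S,
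\]
and we may change $\zeta$ by any $\zeta'\in\operatorname{Lie}S$ with $e^{\zeta'}=I$. Since $\alpha$ is irrational, the elements $e^{-\alpha\zeta'}$ are dense in $S$. So all models in the class have the same $\Cl$, namely $\Cl(M)$ for $M=M_{Z_0,v_0}$.

Let $A$ have central degree and lie in this class. For large $j$, the models of Proposition \ref{central} are homotopic to $A$. The second convergence in that proposition gives $A\in\Cl(M)$. A subsequence of the $M^{(j)}$ converges to a model, so the first convergence gives $M\in\Cl(A)$. In the smooth case we obtain these inclusions for the $C^{s-3}$ closures for every $s$, hence for the $C^\infty$ closures.
\end{proof}

\section{Proof of the global theorems}

\begin{proof}[Proof of Theorem \ref{classification}(2) and of Theorem \ref{density}]
By Corollary \ref{discrete}, the energy attains its minimum on every non-empty open set. By Proposition \ref{lower}, a cocycle realizing this minimum has central degree. So these cocycles are dense.

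By \eqref{basic}, the projection of the degree on $\mathfrak z$ equals that of $\int a$, which is a homotopy invariant. A cocycle of central degree thus minimizes the energy in its homotopy class, and Corollary \ref{discrete} gives openness.

If $A$ has central degree, Corollary \ref{sameclosure} shows that $\Cl(A)$ contains all the cocycles of central degree homotopic to $A$. Being closed, it is the whole homotopy class. Theorem \ref{density} is the case $A=I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}(3)]
By Theorem \ref{regularity} we may assume that $A$ takes values in $L=Z_G(h)$ and has invariant curve $h$. Its degree is then central in $L$. Its homotopy class in $L$ contains a loop $e^{x\zeta}$, and we apply (2) to the group $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}(1)]
Suppose that $\Cl(A)=\Cl(\tilde A)$. Then the cocycles are homotopic. By Corollary \ref{discrete}, $\en\tilde A\le\en A$, with equality only if the degrees agree. The reverse inequality holds by symmetry.

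Conversely, let $A$ and $\tilde A$ be homotopic and of the same degree. By Theorem \ref{regularity} we may assume that both take values in $L=Z_G(h)$ and have invariant curve $h$. By Corollary \ref{sameclosure}, applied to $L$, it suffices to show that they are homotopic in $L$.

They are homotopic in $L$ to loops $e^{x\zeta}$ and $e^{x\tilde\zeta}$ in one maximal torus. By \eqref{basic}, both $\zeta$ and $\tilde\zeta$ project to $h$ on the center of $\fl$. So $\zeta-\tilde\zeta$ lies in the real span of the coroots of $L$. It also lies in the coroot lattice of $G$, since the loops are homotopic in $G$. Choose the simple roots so that $h$ is dominant. The simple coroots of $L$ then form a subset of those of $G$. Hence $\zeta-\tilde\zeta$ lies in the coroot lattice of $L$, as required.
\end{proof}

\section{Cocycles with several frequencies}

We prove Theorem \ref{several}. The example comes from a triple of commuting elements that lie in no common torus, the phenomenon studied in \cite{BFM}. Let $R_\theta$ be the plane rotation of angle $\theta$, and for $x\in\R^d$ put
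\[
P(x)=\diag\big(1,R_{\pi x_1},R_{\pi x_2},R_{\pi(x_1+x_2)}\big),\qquad D_0=\diag(-1,1,-1,1,-1,1,-1),
\]
\[
A(x)=P(x+\alpha)D_0P(x)^{-1}=P(\alpha)P(2x)D_0\in SO(7).
\]
The map $A$ is periodic and depends only on $(x_1,x_2)$. Along each of these two circles it makes a full turn in two orthogonal planes, which is trivial in $\pi_1(SO(7))=\Z/2\Z$. As $\pi_2(SO(7))=0$, the map $A$ is homotopic to a constant.

For $i=1,2$ we have $P(x+e_i)=P(x)D_i$, where $D_i$ is a diagonal matrix of signs. The seven triples formed by corresponding diagonal entries of $D_0,D_1,D_2$ are pairwise distinct. Write a periodic $Y:\T^d\to\mathfrak{so}(7)$ as $\Ad(P)\tilde Y$, and expand the off-diagonal entries of $\tilde Y$ in Fourier series. This diagonalizes $\U_A$, with eigenvalues
\[
e^{\pi i(k\cdot\alpha+l)},\qquad(k,l)\in\Z^{d+1}\setminus2\Z^{d+1}.
\]
By the Diophantine condition they are at distance at least $c(1+|k|)^{-\tau}$ from $1$. So $1-\U_A$ has a tame inverse on $C^\infty$.

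In left trivializations, the derivative of $B\mapsto A^B$ at $B$ is $\Ad(B^{-1})(1-\U_A)\Ad(B)$. These operators have a smooth tame family of inverses. The Nash--Moser theorem \cite[Part III, Theorem 1.1.1]{Ha} states that a smooth tame map with this property is a local diffeomorphism. Hence the conjugacy class of $A$ is open.

A reducible cocycle has a non-zero invariant vector for its operator $\U$, because every constant fixes a Cartan subalgebra. The operator $\U_A$ has none. So no cocycle in this open set is reducible.\qed

\end{document}
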